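\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbb M}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Dom}{\mathcal D}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\tame}{\rightsquigarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global well-posedness of the defocusing continuum Calogero--Moser equation half a derivative below scaling}
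\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The defocusing continuum Calogero--Moser (CCM) equation is known to be globally well-posed in the scaling-critical Hardy space $L^2_+$. We show that, on both the line and the torus, its flow extends to a continuous group on a complete metric vector space $\X$ that contains the supercritical space $H^{-1/2}_+$. The space $\X$ also contains data with real poles of any order and, on the torus, the whole Smirnov class. No smallness assumption or renormalization is needed. On the line these solutions of infinite mass are locally square integrable in space-time and solve the equation pointwise in the upper half-plane. On the torus they are almost periodic, and a mass-preserving scheme of Alama Bronsard and Laurens converges to them. The exponent $-\frac12$ is sharp. Moreover, on the line there is norm inflation in every $H^s_+$ with $s<0$, so no such space can take the place of $\X$. The key observation is that a conservation law of (CCM), which is not coercive in any Sobolev space, is equivalent to the square of a translation-invariant metric.
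\end{abstract}

\section{Introduction}

We study the defocusing continuum Calogero--Moser equation
\begin{equation}\label{CCM}\tag{CCM}
i\partial_tu+\partial_x^2u+2iu\,\partial_x\Pi(|u|^2)=0,\qquad u_{|t=0}=u_0,\qquad (t,x)\in\R\times\M,
\end{equation}
where $\M=\R$ or $\M=\T=\R/2\pi\mathbb Z$, and $\Pi$ is the Riesz--Szeg\H o projector onto nonnegative frequencies. The unknown satisfies $u=\Pi u$. We write $L^2_+=\Pi L^2$ and $H^s_+=\Pi H^s$, and call the elements of $H^\infty_+=\bigcap_sH^s_+$ \emph{smooth}.

Pelinovsky \cite{P} derived this model for envelopes of internal waves in a deep fluid. Its analysis on the Hardy space began with the work of G\'erard--Lenzmann \cite{GL} on the focusing version. On the line, the scaling
\begin{equation}\label{scaling}
u(t,x)\longmapsto\lambda^{1/2}u(\lambda^2t,\lambda x)
\end{equation}
preserves both the equation and the mass, so $L^2_+$ is the critical space. Global well-posedness in $L^2_+$ was proved by Badreddine \cite{B24} on $\T$ and by Killip--Laurens--Vi\c san \cite{KLV} on $\R$; Killip--Marsden--Vi\c san \cite{KMV} gave another proof. Building on \cite{ABCD}, Alama Bronsard--Laurens \cite{ABL} showed that discretizations of the explicit solution formula on $\T$ converge at this same regularity.

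Below the critical regularity, ill-posedness is the general expectation \cite{CCT}. Here we show that \eqref{CCM} is indeed ill-posed in the Sobolev scale, but that it is globally well-posed in a different space, which reaches half a derivative below scaling.

\subsection{Explicit formulas and a conserved metric}

Let $D=-i\partial_x$. For smooth $u$, the Lax pair is
\begin{equation}\label{laxpair}
L_uf=Df+u\Pi(\bar uf),\qquad P_uf=i\partial_x^2f-2u\,\partial_x\Pi(\bar uf).
\end{equation}
Smooth data give global smooth solutions, and these satisfy $\partial_tu=P_uu$ and $\partial_tL_u=[P_u,L_u]$; see \cite{GL,B24,KLV}. Since $P_u$ is skew-symmetric, the generating function
\begin{equation}\label{gen}
\beta_\kappa(u)=\langle(L_u+\kappa)^{-1}u,u\rangle,\qquad\kappa\ge1,
\end{equation}
is conserved. It is bounded above by $\|u\|^2_{H^{-1/2}}$, but it does not control this norm. Our starting point is the identity
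\begin{equation}\label{beta}
\beta_\kappa(u)=\inf_{\varphi\in L^2_+}\Big\{\|\varphi\|_{L^2}^2+\big\|(D+\kappa)^{-1/2}\big[(1-\varphi)u\big]\big\|_{L^2}^2\Big\},
\end{equation}
proved in Section~\ref{sec:lax}. Thus the conservation law controls $u$ in $H^{-1/2}$ after multiplication by a holomorphic cutoff.

Let $\Hol$ be the space of holomorphic functions on $\C_+=\{\Im z>0\}$, with locally uniform convergence. When $\M=\T$ we require them to be of the form $\sum_{k\ge0}\hat u(k)e^{ikz}$. Each $H^s_+$ embeds in $\Hol$. The right side of \eqref{beta} does not involve $\bar u$, and we take it as the definition of $\beta_\kappa(u)\in[0,\infty]$ for every $u\in\Hol$, the last norm being infinite unless $(1-\varphi)u\in H^{-1/2}_+$. Our phase space is
\[
\X=\Big\{u\in\Hol:\ \lim_{\kappa\to\infty}\beta_\kappa(u)=0\Big\},
\]
and the distance between $u$ and $v$ is $\tn{u-v}$, where
\begin{equation}\label{metric}
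\tn u=\inf_{g\in\G}\big\{\|1-g\|_{L^2}+\|gu\|_{H^{-1/2}}\big\},\qquad
\G=\{g\in\Hol:\ |g|\le1,\ 1-g\in L^2_+\}.
\end{equation}
We will see that $\X$ is a vector space, that it is the completion of $H^\infty_+$ for this distance, and that
\[
L^2_+\subset H^{-1/2}_+\subset\X\subset\Hol
\]
with continuous embeddings.

Every $u_0\in\X$ has a self-adjoint Lax operator, and $u_0$ is a bounded functional on its form domain $\Q_{u_0}$. We therefore write the explicit formulas with all operators acting on the test function. On $\T$, with $S$ denoting multiplication by $e^{ix}$, Badreddine's formula \cite{B24} reads
\begin{equation}\label{EFT}
\hat u(t,k)=\big\langle u_0,\big(Se^{it(1+2L_{u_0})}\big)^k1\big\rangle,\qquad k\ge0.
\end{equation}
On $\R$ we use the following dual version of the formula of \cite{KLV}: for $z\in\C_+$,
\begin{equation}\label{EFR}
u(t,z)=\langle u_0,\psi\rangle,
\end{equation}
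where $\psi\in\Q_{u_0}$ is the unique solution of
\begin{equation}\label{kernel}
(w-\bar z)\psi(w)+2t\,(L_{u_0}\psi)(w)=\frac i{2\pi},\qquad w\in\C_+.
\end{equation}
Both formulas descend from G\'erard's formula for the Benjamin--Ono equation \cite{G}.

\subsection{Results}

Our main result is global well-posedness in $\X$.

\begin{thm}\label{thm:main}
Let $\M=\R$ or $\T$. The flow of \eqref{CCM} on $H^\infty_+$ extends uniquely to a continuous map
\[
\R\times\X\to\X,\qquad(t,u_0)\mapsto u(t)=\Phi_tu_0.
\]
The maps $\Phi_t$ form a group and are given by \eqref{EFT} or \eqref{EFR}. They conserve every $\beta_\kappa$, and
\[
\sup_{t\in\R}\tn{u(t)}\le3\,\tn{u_0}.
\]
On $\T$, every solution is almost periodic as a function from $\R$ to $\X$.
\end{thm}

On the line, the nonlinearity makes sense for all these solutions, and the equation holds.

\begin{thm}\label{thm:smoothing}
Let $\M=\R$, $u_0\in\X$ and $T>0$. Then $u(t)/(x+i)\in L^2_+$ for almost every $t$, and
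\begin{equation}\label{LS}
\sup_{x_0\in\R}\int_{-T}^T\!\int_\R\frac{|u(t,x)|^2}{1+(x-x_0)^2}\,dx\,dt\le(\pi+6\kappa T)\,\beta_\kappa(u_0)
\end{equation}
whenever $\beta_\kappa(u_0)\le1$. The map $u_0\mapsto u/(x+i)$ is continuous from $\X$ to $L^2([-T,T]\times\R)$. For all $t\in\R$ and $z\in\C_+$,
\begin{equation}\label{pointwise}
u(t,z)=u_0(z)+\int_0^t\Big[i\partial_z^2u(\tau,z)-\frac{u(\tau,z)}{\pi i}\int_\R\frac{|u(\tau,x)|^2}{(x-z)^2}\,dx\Big]d\tau.
\end{equation}
\end{thm}

Equation \eqref{pointwise} is \eqref{CCM} with $\Pi$ written as a Cauchy integral. The next theorem shows that the exponent $-\frac12$ is optimal, and that one must leave the Sobolev scale to go below $L^2_+$.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(i)] Let $\M=\R$ or $\T$, and $T>0$. The data-to-solution map extends continuously from $H^\infty_+$ to a map $H^s_+\to C([-T,T];\Hol)$ if and only if $s\ge-\frac12$.
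\item[(ii)] Let $\M=\R$, $s<0$ and $\eps>0$. There are a smooth solution $u$ and a time $0<t<\eps$ with $\|u(0)\|_{H^s}<\eps$ and $\|u(t)\|_{H^s}>1/\eps$.
\end{itemize}
\end{thm}

Finally, the solutions on $\T$ can be computed. Let $\Pi_n$ be the projector onto the space $\mathcal P_n$ spanned by $e^{ikx}$, $0\le k<n$. The operator $L^{(n)}=D+\Pi_nu_0\Pi_n\bar u_0\Pi_n$ involves only $n$ coefficients of $u_0$. The scheme of \cite{ABL} with the mass-preserving truncation parameters $n(k)=K-k$ is
\begin{equation}\label{scheme}
u_K(t,z)=\sum_{k=0}^{K-1}\langle u^k,1\rangle e^{ikz},\qquad u^0=\Pi_Ku_0,\qquad u^k=e^{-it(1+2L^{(K-k)})}S^*u^{k-1}.
\end{equation}

\begin{thm}\label{thm:scheme}
Let $\M=\T$ and $u_0\in\X$. For all $T,y>0$, we have $u_K(t,z)\to u(t,z)$ as $K\to\infty$, uniformly for $|t|\le T$ and $\Im z\ge y$.
\end{thm}

\noindent{\bf Example: Dirac masses and poles.}
The space $\X$ is much larger than $H^{-1/2}_+$; see Example~\ref{ex}. On $\T$ it contains the projected Dirac comb $(1-e^{ix})^{-1}$, the Hardy space version of the datum in Talbot's experiment discussed in \cite{ABL}. It even contains functions such as $\exp\big((1-e^{iz})^{-1/2}\big)$, which have no distributional boundary values. On $\R$ it contains $(x+i0)^{-n}$ for all $n\ge1$. For $n\ge2$, self-similarity shows that the free Schr\"odinger evolution of this datum is not square integrable near $(t,x)=(0,0)$. For such data, \eqref{LS} is a purely nonlinear effect.
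\medskip

\noindent{\bf Comparison with results in the literature.}
To our knowledge, all previous well-posedness results for \eqref{CCM} require data that are at least locally in $L^2$. Besides \cite{B24,KLV,KMV}, this includes the recent work without the Hardy space constraint \cite{CFL,H}. Almost periodicity for data in $L^2_+(\T)$ is due to Badreddine \cite{B26}, who also makes essential use of \eqref{gen}. For such data, \cite{ABL} gives convergence of \eqref{scheme} in $L^2$.

The closest precedent for Theorem~\ref{thm:main} is the extension of the cubic Szeg\H o flow to $L^2_+$ by G\'erard--Pushnitski \cite{GP}. It also combines an explicit formula with a Lax operator that cannot be constructed perturbatively, but there the phase space is controlled by the mass. We take from \cite{B24,KLV,ABL} the strategy of obtaining weak convergence from the explicit formula and upgrading it by a conservation law. In those works $L_u$ is a small perturbation of $D$, which is false on $\X$. We use instead Sarason's view \cite{S} of an unbounded co-analytic Toeplitz operator as the adjoint of a multiplication operator, together with convergence of forms in the sense of Mosco \cite{M}. Quotient representations of Bergman functions related to \eqref{beta} appear in \cite{AHMR}. The use of microscopic conservation laws to prove local smoothing at low regularity follows Killip--Vi\c san \cite{KV}.

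\begin{rem}
As in \cite{B24,KLV}, uniqueness means uniqueness of the continuous extension. We do not claim uniqueness among all solutions of \eqref{pointwise}. The defocusing sign is essential, since smooth solutions of the focusing equation can blow up \cite{KKK,CL}.
\end{rem}

\subsection{Outline}
Section~\ref{sec:space} describes the space $\X$. In Section~\ref{sec:wp} we construct the Lax operator, give a meaning to the explicit formulas, and prove Theorems~\ref{thm:main} and~\ref{thm:scheme}. Theorems~\ref{thm:smoothing} and~\ref{thm:sharp} are proved in Sections~\ref{sec:smoothing} and~\ref{sec:sharp}.

\section{The phase space}\label{sec:space}

\subsection{Norms and kernels}

We set $\langle f,g\rangle=\int_\R f\bar g\,dx$ or $\frac1{2\pi}\int_\T f\bar g\,dx$, and write $\|\cdot\|$ for the associated norm and $\hat f(\xi)=\langle f,e^{i\xi x}\rangle$. For $\kappa\ge1$ let $\|f\|_{H^s_\kappa}=\|(D+\kappa)^sf\|$. We abbreviate $\A=H^{-1/2}_+$ and $\|\cdot\|_{\A_\kappa}=\|\cdot\|_{H^{-1/2}_\kappa}$, and drop the index from norms when $\kappa=1$.

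Point evaluation is given by $f(z)=\langle f,k_z\rangle$, where $k_z\in H^\infty_+$ is the Szeg\H o kernel
\[
k_z(x)=\frac i{2\pi(x-\bar z)}\quad\text{on }\R,\qquad k_z(x)=\frac1{1-e^{i(x-\bar z)}}\quad\text{on }\T.
\]
For bounded sequences in $H^s_+$, weak convergence is therefore the same as convergence in $\Hol$.

By Plancherel's theorem, $\A$ is a Bergman space:
\[
\|f\|_{\A_\kappa}^2=2\int_0^\infty e^{-2\kappa y}\|f(\cdot+iy)\|^2\,dy,\qquad f\in\A.
\]
Let $L^\infty_+$ denote the bounded elements of $\Hol$. The last formula and the density of $L^2_+$ show that $L^\infty_+$ acts on $\A$ by multiplication. Using also dominated convergence, we get for $f\in\A$
\begin{equation}\label{mult}
\|hf\|_{\A_\kappa}\le\|h\|_\infty\|f\|_{\A_\kappa},\qquad\|h_nf\|_{\A_\kappa}\to0\ \text{ if }h_n\to0\text{ boundedly and pointwise in }\C_+.
\end{equation}

Weak compactness of the pairs $(\varphi,(1-\varphi)u)$ in $L^2_+\times\A$ has two consequences. The infimum in \eqref{beta} is attained when it is finite, and $\beta_\kappa$ is lower semicontinuous on $\Hol$. Evaluating a minimizing pair at $z$ gives
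\begin{equation}\label{ptbound}
|u(z)|\le2\sqrt{\beta_\kappa(u)}\,\|k_z\|_{H^{1/2}_\kappa}\qquad\text{if }\ 4\beta_\kappa(u)\|k_z\|^2\le1,
\end{equation}
because then $|\varphi(z)|\le\frac12$.

\subsection{Metric properties and examples}

Define $\tn u_\kappa$ as in \eqref{metric}, with $\A_\kappa$ in place of $H^{-1/2}$. The set $\G$ is closed under products, and $\|1-g_1g_2\|\le\|1-g_1\|+\|1-g_2\|$. With \eqref{mult}, this gives
\[
\tn{u+v}_\kappa\le\tn u_\kappa+\tn v_\kappa.
\]

\begin{lem}\label{lem:cut}
For each $\varphi\in L^2_+$ there is $h\in\G$ such that $g=h(1-\varphi)\in\G$ and
\[
\|1-h\|\le\sqrt2\,\|\varphi\|,\qquad\|1-g\|\le(1+\sqrt2)\|\varphi\|.
\]
Consequently, for all $u\in\Hol$,
\begin{equation}\label{equiv}
\sqrt{\beta_\kappa(u)}\le\tn u_\kappa\le3\sqrt{\beta_\kappa(u)}.
\end{equation}
\end{lem}

\begin{proof}
Since $\log^+|1-\varphi|\le|\varphi|$, there is $W\in L^2_+$ with $\Re W=\log^+|1-\varphi|$ on $\M$ and $\|W\|\le\sqrt2\|\varphi\|$. Put $h=e^{-W}$. As $\Re W\ge0$ in $\C_+$, we have $|h|\le1$ and $|1-h|\le|W|$ there. Moreover $1-g=(1-h)+h\varphi\in L^2_+$, and $|g|\le1$ on $\M$, hence in $\C_+$. The upper bound in \eqref{equiv} follows from \eqref{mult} and Cauchy--Schwarz, since $(1+\sqrt2)^2+1\le9$. The lower bound is immediate.
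\end{proof}

Applying the lemma to $\eps\theta$, for a given $\theta\in L^2_+$, produces $h_\eps\in\G$ with
\begin{equation}\label{trunc}
h_\eps\theta\in L^\infty_+,\qquad\|1-h_\eps\|\to0,\qquad\|h_\eps\theta-\theta\|\to0\qquad\text{as }\eps\to0.
\end{equation}
Also, $\|f\|_{\A_\kappa}\to0$ as $\kappa\to\infty$ for each $f\in\A$. Hence $u\in\X$ if and only if there are functions $g_n$ with
\begin{equation}\label{char}
1-g_n\to0\ \text{ in }L^2_+\qquad\text{and}\qquad g_nu\in\A,
\end{equation}
and they may be chosen in $\G$.

\begin{ex}\label{ex}
On $\T$, let $u=f/F$ with $f\in\A$ and $F\in L^2_+$ outer. By Beurling's theorem there are polynomials $p_n$ with $p_nF\to1$ in $L^2_+$, so \eqref{char} holds. Thus $\X$ contains the Smirnov class, and in particular the Hardy spaces of every exponent $p>0$. On $\R$, the cutoffs $(x/(x+i\eps))^n$ show that $(x+i0)^{-n}\in\X$.
\end{ex}

\begin{prop}\label{prop:X}
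The set $\X$ is a vector space and is complete for the distance $\tn{u-v}$. The embeddings $\A\subset\X\subset\Hol$ are continuous, and $H^\infty_+$ is dense in $\X$. Moreover, for $u_n,u\in\X$,
\begin{equation}\label{RR}
u_n\to u\text{ in }\X\iff u_n\to u\text{ in }\Hol\ \text{ and }\ \beta_\kappa(u_n)\to\beta_\kappa(u)\text{ for all }\kappa\ge1.
\end{equation}
\end{prop}

\begin{proof}
Linearity follows from \eqref{char}. The embeddings follow from $\tn u\le\|u\|_\A$ and from \eqref{ptbound}. A Cauchy sequence $u_n$ converges in $\Hol$ to some $u$, and lower semicontinuity gives
\[
\tn{u-u_n}\le3\liminf_m\tn{u_m-u_n}\xrightarrow{n\to\infty}0.
\]
Then $\tn u_\kappa\le\tn{u-u_n}+\tn{u_n}_\kappa$ shows that $u\in\X$. For density, take $g_n\in\G$ as in \eqref{char}. We have
\[
\tn{u-g_nu}\le\|1-g_m\|+\|(1-g_n)g_mu\|_\A,
\]
and the right side tends to zero when $n\to\infty$ and then $m\to\infty$. So $\A$ is dense in $\X$, and hence so is $H^\infty_+$.

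We turn to \eqref{RR}. Suppose $u_n\to u$ in $\X$, and choose $g_n\in\G$ with $\|1-g_n\|+\|g_n(u_n-u)\|_\A\to0$. Let $\varphi$ be a minimizer for $\beta_\kappa(u)$. Take $h_\eps$ from \eqref{trunc} with $\theta=\varphi$, so that $F=h_\eps(1-\varphi)$ is bounded. Testing \eqref{beta} with $1-g_nF$ gives
\[
\limsup_n\beta_\kappa(u_n)\le\|1-F\|^2+\|(1-\varphi)u\|_{\A_\kappa}^2.
\]
The right side tends to $\beta_\kappa(u)$ as $\eps\to0$. With lower semicontinuity, this proves the direct implication.

Conversely, assume the right side of \eqref{RR}. Fix $\kappa$, let $\varphi_n$ be minimizers, and put $a_n=(1-\varphi_n)u_n$. Any subsequence has a further subsequence along which $(\varphi_n,a_n)\wk(\varphi,a)$, with $a=(1-\varphi)u$. Since
\[
\|\varphi\|^2+\|a\|^2_{\A_\kappa}\ge\beta_\kappa(u)=\lim_n\big(\|\varphi_n\|^2+\|a_n\|^2_{\A_\kappa}\big),
\]
the convergence is strong and equality holds. Let $h_n,g_n$ and $h,g$ be associated with $\varphi_n$ and $\varphi$ by Lemma~\ref{lem:cut}. By \eqref{mult},
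\[
g_ng\,(u_n-u)=h_ng\,(a_n-a)+(h_ng-hg_n)\,a\longrightarrow0\quad\text{in }\A,
\]
because $h_ng-hg_n=h_nh(\varphi_n-\varphi)$ is bounded by $2$ and tends to zero pointwise. Thus $\limsup_n\tn{u_n-u}\le6\sqrt{\beta_\kappa(u)}$. Now let $\kappa\to\infty$.
\end{proof}

\subsection{Tame convergence}

We call a subset of $\X$ \emph{equicontinuous} if $\beta_\kappa\to0$ uniformly on it as $\kappa\to\infty$. We say that $u_n$ converges \emph{tamely} to $u$, and write $u_n\tame u$, if $\{u_n\}$ is equicontinuous and $u_n\to u$ in $\Hol$. In that case $u\in\X$, by lower semicontinuity. Convergence in $\X$ implies tame convergence, by \eqref{RR} and the monotonicity of $\beta_\kappa$ in $\kappa$. By \eqref{ptbound} and Montel's theorem, every equicontinuous sequence has a tamely convergent subsequence.

For $u\in\X$ let
\[
\Dom_u=\{\theta\in L^2_+:\ u\theta\in\A\}.
\]
This space is dense in $L^2_+$, because it contains $g_n\theta$ for $\theta\in L^2_+\cap L^\infty_+$ and $g_n\in\G$ as in \eqref{char}. The following lemma replaces the relative bounds of the $L^2$ theory.

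\begin{lem}\label{lem:recov}
If $u_n\tame u$ and $\theta\in\Dom_u$, then there are $\theta_n\in\Dom_{u_n}$ with $\theta_n\to\theta$ in $L^2_+$ and $u_n\theta_n\to u\theta$ in $\A$.
\end{lem}

\begin{proof}
Let $d_n=\inf\{\|\theta'-\theta\|+\|u_n\theta'-u\theta\|_\A:\theta'\in\Dom_{u_n}\}$. We must show that $d_n\to0$. By \eqref{trunc} and \eqref{mult} we may assume that $\theta$ is bounded, say $|\theta|\le1$.

Given $\eps>0$, choose $\kappa$ and $g_n\in\G$ with $\|1-g_n\|+\|g_nu_n\|_{\A_\kappa}\le\eps$ for all $n$. Pass to a subsequence realizing $\limsup d_n$, along which $g_n\to g$ in $\Hol$. Then $g\in\G$ and $\|1-g\|\le\eps$. The functions $f_n=g_nu_n-gu$ tend to zero weakly in $\A$, and $\|f_n\|_{\A_\kappa}\le2\eps$.

The part of $f_n$ with frequencies above $\kappa$ has $\A$-norm at most $3\eps$. The remaining part is uniformly bounded and tends to zero pointwise on $\M$, so its product with $\theta$ tends to zero in $L^2$. Taking $\theta'=g_n\theta$, for which $u_n\theta'-u\theta=\theta f_n-(1-g)u\theta$, we find
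\[
\limsup_nd_n\le4\eps+\|(1-g)u\theta\|_\A.
\]
By \eqref{mult}, the right side tends to zero with $\eps$.
\end{proof}

\begin{rem}\label{rem:compact}
On $\T$ we have $1\in L^2_+$, so the lemma applies to $\theta=1-\varphi$, with $\varphi$ a minimizer for $\beta_\kappa(u)$. It gives $\limsup\beta_\kappa(u_n)\le\beta_\kappa(u)$. By \eqref{RR}, tame convergence on $\T$ is then the same as convergence in $\X$, and equicontinuous sets are precompact.
\end{rem}

\section{Proof of well-posedness}\label{sec:wp}

We first construct $L_u$ for $u\in\X$ and show that it is stable under tame convergence. We deduce that the explicit formulas are continuous for tame convergence. This gives the group law, which in turn gives conservation of $\beta_\kappa$, and we conclude by \eqref{RR}.

\subsection{The Lax operator}\label{sec:lax}

Let $u\in\X$. Define $\Q_u$ as the set of $f\in H^{1/2}_+$ for which there is an element $T_{\bar u}f\in L^2_+$ with
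\begin{equation}\label{adjoint}
\langle u\theta,f\rangle=\langle\theta,T_{\bar u}f\rangle\qquad\text{for all }\theta\in\Dom_u.
\end{equation}
This element is unique because $\Dom_u$ is dense. We have $k_z\in\Q_u$, with $T_{\bar u}k_z=\overline{u(z)}k_z$. On $\T$ we also have $e^{ikx}\in\Q_u$, with $T_{\bar u}e^{ikx}=\sum_{j=0}^k\overline{\hat u(k-j)}e^{ijx}$. The quadratic form
\[
q_\kappa(f)=q^u_\kappa(f)=\|f\|^2_{H^{1/2}_\kappa}+\|T_{\bar u}f\|^2,\qquad f\in\Q_u,
\]
is thus densely defined, and it is closed by \eqref{adjoint}. We let $L_u+\kappa$ be the associated self-adjoint operator on $L^2_+$. For smooth $u$ we have $\Q_u=H^{1/2}_+$, and we recover \eqref{laxpair}.

By \eqref{adjoint}, the graph of $T_{\bar u}$ is the annihilator of the closed subspace $\{(a,\theta):a+u\theta=0\}$ of $\A\times L^2_+$. The dual of $(\Q_u,q_\kappa)$ is the corresponding quotient, which is a space of holomorphic functions:
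\begin{equation}\label{dual}
\Q_u^*=\A+uL^2_+,\qquad\|F\|_{*,\kappa}^2=\min\big\{\|a\|_{\A_\kappa}^2+\|\theta\|^2:\ F=a+u\theta\big\}.
\end{equation}
The pairing is $\langle a+u\theta,f\rangle=\langle a,f\rangle+\langle\theta,T_{\bar u}f\rangle$, and it extends the $L^2$ inner product. We will use four consequences.

\begin{itemize}
\item[(a)] We have $\langle F,k_z\rangle=F(z)$, so the kernels span a dense subspace of $\Q_u$. On $\T$ we have $\langle F,e^{ikx}\rangle=\hat F(k)$, so polynomials are dense as well.
\item[(b)] For $f\in\Q_u$, the function $L_uf=Df+uT_{\bar u}f$ lies in $\Q_u^*$, and $L_u+\kappa:\Q_u\to\Q_u^*$ is the Riesz isomorphism.
\item[(c)] For $h\in L^\infty_+$ we have $\|hF\|_{*,\kappa}\le\|h\|_\infty\|F\|_{*,\kappa}$.
\item[(d)] We have $u\in\Q_u^*$, and $\|u\|^2_{*,\kappa}$ is the right side of \eqref{beta}. By (b), this proves that \eqref{gen} and \eqref{beta} agree. In particular,
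\begin{equation}\label{CS}
|\langle u,f\rangle|^2\le\beta_\kappa(u)\,q_\kappa(f),\qquad f\in\Q_u.
\end{equation}
\end{itemize}

\subsection{Resolvent convergence}

\begin{prop}\label{prop:stab}
Let $u_n\tame u$, and let $f_n\in\Q_{u_n}$ satisfy $q_1^{u_n}(f_n)\le C$.
\begin{itemize}
\item[(i)] If $f_n\wk f$ in $L^2_+$, then $f\in\Q_u$ and $T_{\bar u_n}f_n\wk T_{\bar u}f$. In particular, $q_1^u(f)\le\liminf q_1^{u_n}(f_n)$ and $L_{u_n}f_n\to L_uf$ in $\Hol$.
\item[(ii)] If $f_n\to f$ in $L^2_+$, then $\langle u_n,f_n\rangle\to\langle u,f\rangle$.
\item[(iii)] We have $L_{u_n}\to L_u$ in the strong resolvent sense, and $(L_{u_n}+\kappa)^{-1}u_n\wk(L_u+\kappa)^{-1}u$ in $H^{1/2}_+$ for each $\kappa\ge1$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We have $f_n\wk f$ in $H^{1/2}_+$. Let $\tau$ be a weak limit point of $T_{\bar u_n}f_n$. Given $\theta\in\Dom_u$, take $\theta_n$ from Lemma~\ref{lem:recov} and pass to the limit in $\langle u_n\theta_n,f_n\rangle=\langle\theta_n,T_{\bar u_n}f_n\rangle$. This gives \eqref{adjoint} with $T_{\bar u}f=\tau$.

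(ii) Let $p$ be a finite combination of kernels. Then $\langle u_n,p\rangle\to\langle u,p\rangle$ and $q_1^{u_n}(p)\to q_1^u(p)$. By \eqref{CS},
\[
\limsup_n|\langle u_n,f_n\rangle-\langle u,p\rangle|^2\le\sup_n\beta_\kappa(u_n)\,\big(2C+2q_1^u(p)+\kappa\|f-p\|^2\big).
\]
Let $p\to f$ in $\Q_u$. The right side is then at most $4C\sup_n\beta_\kappa(u_n)$, which tends to zero as $\kappa\to\infty$.

(iii) Let $F\in L^2_+$ and $r_n=(L_{u_n}+1)^{-1}F$, so that $q_1^{u_n}(r_n)\le\|F\|^2$. By (i), any weak limit point $r$ lies in $\Q_u$ and satisfies $(L_u+1)r=F$. Hence $r_n\wk r=(L_u+1)^{-1}F$. Since $q_1^{u_n}(r_n)=\langle F,r_n\rangle\to q_1^u(r)$, the pairs $(r_n,T_{\bar u_n}r_n)$ converge strongly in $H^{1/2}_+\times L^2_+$. Finally, $m_n=(L_{u_n}+\kappa)^{-1}u_n$ satisfies $q_\kappa^{u_n}(m_n)=\beta_\kappa(u_n)$, which is bounded, and (i) identifies its weak limit in the same way.
\end{proof}

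Recall that strong resolvent convergence of self-adjoint operators implies strong convergence of the unitary groups, uniformly on bounded time intervals \cite[Thm.~IX.2.16]{K}.

\subsection{The explicit formula on the torus}

Let $u\in\X$, take $\kappa$ with $\beta:=\beta_\kappa(u)<1$, and let $f$ be a polynomial. Then $T_{\bar u}Sf=ST_{\bar u}f+\overline{\langle u,Sf\rangle}$, so
\[
q_\kappa(Sf)=q_\kappa(f)+\|f\|^2+|\langle u,Sf\rangle|^2.
\]
Similarly, $q_\kappa(1)=\kappa+|\langle u,1\rangle|^2$. Using \eqref{CS}, we obtain
\begin{equation}\label{shiftT}
q_\kappa(Sf)\le\frac{q_\kappa(f)+\|f\|^2}{1-\beta},\qquad q_\kappa(1)\le\frac\kappa{1-\beta}.
\end{equation}
By density, $S$ is bounded on $\Q_u$ and \eqref{shiftT} holds for all $f\in\Q_u$. The group $e^{itL_u}$ preserves $q_\kappa$. By induction, the unit vectors $f_k(t;u)=(Se^{it(1+2L_u)})^k1$ therefore satisfy
\begin{equation}\label{growth}
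|\langle u,f_k(t;u)\rangle|^2\le q_\kappa\big(f_k(t;u)\big)\le\frac{\kappa+k}{(1-\beta)^{k+1}}.
\end{equation}
Since $\beta$ can be made arbitrarily small, the series
\[
\Phi_tu(z)=\sum_{k\ge0}\langle u,f_k(t;u)\rangle e^{ikz}
\]
converges for all $z\in\C_+$, uniformly for $t\in\R$ and $u$ in an equicontinuous set. For smooth $u$ it is the solution of \eqref{CCM}, by \cite{B24}.

\begin{prop}\label{prop:T}
On $\T$, if $u_n\tame u$ and $t_n\to t$, then $\Phi_{t_n}u_n(z)\to\Phi_tu(z)$ for each $z\in\C_+$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:stab}(iii), $f_k(t_n;u_n)\to f_k(t;u)$ in $L^2_+$. By \eqref{growth} and Proposition~\ref{prop:stab}(ii), each term of the series converges. The tails are uniformly small.
\end{proof}

\subsection{The explicit formula on the line}

We use the following facts from \cite[Prop.~2.3]{KLV}. Along a smooth solution $u$, the equation $\partial_tF=P_uF$ has a unitary propagator on $L^2_+$ which preserves $H^\infty_+$. If $U(t)$ is the propagator from time $0$ to time $t$, then
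\[
u(t)=U(t)u_0,\qquad L_{u(t)}U(t)=U(t)L_{u_0}.
\]

We also need two commutators. If $G$ and $xG$ are smooth, the Cauchy integral gives $\Pi(x\bar uG)=x\Pi(\bar uG)+\frac1{2\pi i}\langle G,u\rangle$. Hence
\[
[x,P_u]G=2L_uG,\qquad[x,L_u]G=iG+\tfrac i{2\pi}\langle G,u\rangle u.
\]
Taking $G=\chi F$, with $F$ smooth and $\chi=(x-\bar z)^{-1}$ for some $z\in\C_+$, we get
\begin{equation}\label{comm}
[\chi,P_u]F=-2\chi L_u(\chi F),\qquad[L_u,\chi]F=i\chi^2F+\tfrac i{2\pi}\langle\chi F,u\rangle\chi u.
\end{equation}

\begin{lem}\label{lem:smooth}
If $u_0$ is smooth, then $\psi=U(t)^*k_z$ satisfies \eqref{EFR} and \eqref{kernel}, and
\begin{equation}\label{psienergy}
q_1^{u_0}(\psi)=\|k_z\|^2_{H^{1/2}}+|u(t,z)|^2\|k_z\|^2.
\end{equation}
\end{lem}

\begin{proof}
Formula \eqref{EFR} follows from $u(t)=U(t)u_0$, and \eqref{psienergy} from $q_1^{u_0}(\psi)=q_1^{u(t)}(k_z)$.

For \eqref{kernel} we argue as in \cite{G,KLV}. Fix $w\in\C_+$ and set
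\[
F(t)=U(t)k_w,\qquad c=\frac i{2\pi},\qquad\chi=\frac1{x+iy},\qquad e_y=iy\chi.
\]
The function $G_y=e_y(xF-c)=iyF+y^2\chi F-ce_y$ is smooth, and $G_y(0)=\bar we_yk_w$. By \eqref{comm},
\[
(\partial_t-P_u)G_y=2e_yL_u(e_yF)+c\,P_ue_y,\qquad P_ue_y=ie_y''-2\,\overline{u(iy)}\,u\,e_y'.
\]
As $y\to\infty$, the source term tends to $2L_uF=2U(t)L_{u_0}k_w$ in $L^2$, boundedly on compact time intervals. By Duhamel's formula, $G_y(t)\to U(t)(\bar w+2tL_{u_0})k_w$ in $L^2$. Evaluating at $z$ gives
\[
z\langle k_w,\psi\rangle-c=\langle(\bar w+2tL_{u_0})k_w,\psi\rangle,
\]
which is the complex conjugate of \eqref{kernel}.
\end{proof}

For rough data, the following identity gives both uniqueness and compactness.

\begin{lem}\label{lem:norm}
Let $u_0\in\X$. Every solution $\psi\in\Q_{u_0}$ of \eqref{kernel} satisfies $\|\psi\|=\|k_z\|$. In particular, there is at most one solution.
\end{lem}

\begin{proof}
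Write $u=u_0$, and let $S_\eta$ be multiplication by $e^{i\eta x}$, $\eta\ge0$. We first claim that
\begin{equation}\label{shiftR}
q_1(S_\eta f)\le e^{(1+\beta_1(u))\eta}\,q_1(f),\qquad f\in\Q_u.
\end{equation}
If $u$ is smooth, Plancherel's theorem gives
\[
q_1(S_\eta f)=q_1(f)+\int_0^\eta\Big(\|f\|^2+\frac1{2\pi}|\langle u,S_\sigma f\rangle|^2\Big)d\sigma,
\]
and \eqref{shiftR} follows from \eqref{CS} and Gronwall's inequality. In general, take smooth $u_n\to u$ in $\X$. When $f$ is a combination of kernels, \eqref{shiftR} passes to the limit by Proposition~\ref{prop:stab}(i) and \eqref{RR}. It extends to $\Q_u$ by density.

Now put $f=\psi-k_z$. Equation \eqref{kernel} says that
\begin{equation}\label{xf}
xf=\bar zf-2tL_u\psi\in\Q_u^*.
\end{equation}
The functions $(e^{i\eta x}-1)/(i\eta x)$ are bounded by $1$ on $\overline{\C_+}$ and tend to $1$ pointwise as $\eta\downarrow0$. By \eqref{dual} and \eqref{mult}, it follows that $(S_\eta f-f)/\eta\to ixf$ strongly in $\Q_u^*$. By \eqref{shiftR}, $S_\eta f\wk f$ in $\Q_u$. Since $S_\eta$ is an isometry of $L^2_+$,
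\[
0=\Re\big\langle\eta^{-1}(S_\eta f-f),\,S_\eta f+f\big\rangle\longrightarrow-2\Im\langle xf,f\rangle.
\]
Let $y=\Im z$. Evaluating \eqref{xf} at $z$ gives $2t(L_u\psi)(z)=-2iyf(z)$. As $\langle L_u\psi,\psi\rangle$ is real,
\[
0=\Im\langle xf,f\rangle=-y\|f\|^2+2t\Im(L_u\psi)(z)=-y\big(\|f\|^2+2\Re\langle f,k_z\rangle\big).
\]
This means $\|k_z+f\|=\|k_z\|$. The set of solutions is affine and lies in a sphere, so it has at most one point.
\end{proof}

\begin{prop}\label{prop:R}
On $\R$, equation \eqref{kernel} has a unique solution $\psi\in\Q_{u_0}$ for every $u_0\in\X$, $t\in\R$ and $z\in\C_+$. Set $\Phi_tu_0(z)=\langle u_0,\psi\rangle$. If $u_n\tame u_0$ and $t_n\to t$, then $\Phi_{t_n}u_n(z)\to\Phi_tu_0(z)$.
\end{prop}

\begin{proof}
For smooth data, \eqref{psienergy}, \eqref{ptbound} and the conservation of $\beta_\kappa$ give
\begin{equation}\label{psibound}
q_1^{u_0}(\psi)\le2\|k_z\|^2_{H^{1/2}_\kappa}\qquad\text{if }\ 4\beta_\kappa(u_0)\|k_z\|^2<1.
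\end{equation}
Approximate a general $u_0$ in $\X$ by smooth data. By Proposition~\ref{prop:stab}(i) and \eqref{RR}, a weak limit point of the corresponding functions $\psi$ solves \eqref{kernel} and satisfies \eqref{psibound}. Uniqueness is Lemma~\ref{lem:norm}.

Now let $u_n\tame u_0$ be arbitrary, and let $\psi_n$ correspond to $(u_n,t_n)$. By \eqref{psibound}, $q_1^{u_n}(\psi_n)$ is bounded. Every weak limit point solves \eqref{kernel}, so $\psi_n\wk\psi$. The convergence is strong in $L^2$ by Lemma~\ref{lem:norm}, and Proposition~\ref{prop:stab}(ii) applies.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:scheme}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We treat both geometries together, using Propositions~\ref{prop:T} and~\ref{prop:R}. Let $u\in\X$ and take smooth $u_n\to u$ in $\X$. The smooth flow conserves $\beta_\kappa$, so $\{\Phi_tu_n\}$ is equicontinuous. It converges pointwise, hence $\Phi_tu_n\tame\Phi_tu$ by \eqref{ptbound} and Montel's theorem. Thus $\Phi_tu\in\X$, and by lower semicontinuity and \eqref{RR},
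\[
\beta_\kappa(\Phi_tu)\le\beta_\kappa(u).
\]
We may apply the same propositions to the sequence $\Phi_tu_n$ and pass to the limit in $\Phi_s\Phi_tu_n=\Phi_{s+t}u_n$. This proves the group law. Taking $s=-t$ gives $\beta_\kappa(u)\le\beta_\kappa(\Phi_tu)$, so $\beta_\kappa$ is conserved. The bound on $\tn{u(t)}$ follows from \eqref{equiv}.

Now let $u_n\to u$ be any convergent sequence in $\X$, and let $t_n\to t$. Then
\[
\beta_\kappa(\Phi_{t_n}u_n)=\beta_\kappa(u_n)\to\beta_\kappa(u)=\beta_\kappa(\Phi_tu),
\]
and $\Phi_{t_n}u_n\to\Phi_tu$ in $\Hol$ as before. By \eqref{RR}, the convergence holds in $\X$. The extension is unique by density.

It remains to prove almost periodicity on $\T$. The space $\Q_u$ embeds compactly in $L^2_+$, so the unitary group $e^{itL_u}$ on $(\Q_u,q_1)$ has pure point spectrum. It therefore sends almost periodic $\Q_u$-valued functions of $t$ to almost periodic ones, and so does the bounded operator $S$. By \eqref{EFT}, each Fourier coefficient of the solution is almost periodic. Given a sequence $t_n$, we may thus extract a subsequence along which every $\hat u(\cdot+t_n,k)$ converges uniformly on $\R$. The orbit has compact closure in $\X$ by Remark~\ref{rem:compact}. On this compact set the map sending a function to its coefficients is continuous and injective, so its inverse is uniformly continuous. Hence $u(\cdot+t_n)$ converges uniformly in $\X$, which is Bochner's criterion.
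\end{proof}

\begin{rem}
In both geometries, $m=(L_u+\kappa)^{-1}u$ satisfies $\partial_tm=i\partial_z^2m-2u\,\partial_zT_{\bar u}m$ pointwise on $\R\times\C_+$. For smooth solutions this is $\partial_tm=P_um$, and its integrated form passes to the limit by Proposition~\ref{prop:stab}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:scheme}]
Taking adjoints in \eqref{scheme}, we have for $k<K$
\[
\hat u_K(t,k)=\langle\Pi_Ku_0,f_k^K(t)\rangle,\qquad f_k^K(t)=Se^{it(1+2L^{(K-1)})}\cdots Se^{it(1+2L^{(K-k)})}1.
\]
Both $L^{(n)}$ and $T_{\bar u_0}$ preserve $\mathcal P_n$, and $\langle(L^{(n)}+\kappa)p,p\rangle=q_\kappa(p)$ for $p\in\mathcal P_n$. Since $S\mathcal P_n\subset\mathcal P_{n+1}$, each group $e^{2itL^{(n)}}$ in the product acts on an element of $\mathcal P_n$, and so preserves the \emph{untruncated} form $q_\kappa$. This is where the choice $n(k)=K-k$ is used. It follows that $f_k^K\in\mathcal P_K$, that $\hat u_K(t,k)=\langle u_0,f_k^K(t)\rangle$, and that $f_k^K$ obeys \eqref{growth}.

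For $p\in\mathcal P_n$, the vector $(L^{(n)}+1)^{-1}p$ is the $q_1$-orthogonal projection of $(L_{u_0}+1)^{-1}p$ onto $\mathcal P_n$. Polynomials are dense in $\Q_{u_0}$, so $L^{(n)}\to L_{u_0}$ in the strong resolvent sense. If $t_K\to t$, then $f_k^K(t_K)\to f_k(t;u_0)$ in $L^2$, and hence weakly in $\Q_{u_0}$. Thus each coefficient converges uniformly on $[-T,T]$. The bound \eqref{growth} controls the tails.
\end{proof}

\section{Local smoothing on the line}\label{sec:smoothing}

Fix $T>0$ and set
\[
N(h)^2=\sup_{x_0\in\R}\int_{-T}^T\!\int_\R\frac{|h(t,x)|^2}{1+(x-x_0)^2}\,dx\,dt.
\]
To rule out a defect measure in the limit of $|u_n|^2$, we estimate all solutions of $\partial_th=P_uh$, and not only $u$ itself.

\begin{prop}\label{prop:LS}
Let $u$ be a smooth solution with $\beta:=\beta_\kappa(u_0)\le1$, and let $C_0=\pi+6\kappa T$. Then $N(u)^2\le C_0\beta$. Moreover, for $h(t)=U(t)h_0$ with $h_0$ smooth,
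\[
N(h)^2\le2C_0E,\qquad E=\langle(L_{u_0}+\kappa)^{-1}h_0,h_0\rangle.
\]
\end{prop}

\begin{proof}
Let $f=(L_u+\kappa)^{-1}h$. Then $\partial_tf=P_uf$, and $\langle h,f\rangle=\|h\|^2_{*,\kappa}=q_\kappa(f)=E$ at all times. For $F\in L^\infty_+$ we claim that
\begin{equation}\label{pos}
|\langle Fh,f\rangle|\le\|F\|_\infty E,\qquad|\Re\langle Fh,f\rangle|\le\|\Re F\|_\infty E.
\end{equation}
The first bound is property (c) of Section~\ref{sec:lax}. If $\Re F\ge0$, it gives $\Re\langle e^{-\eps F}h,f\rangle\le E$ for $\eps\ge0$, and differentiating at $\eps=0$ yields $\Re\langle Fh,f\rangle\ge0$. Applying this to $\|\Re F\|_\infty\pm F$ proves the second bound.

Let $\chi=(x-x_0+iy)^{-1}$ with $y\ge1$. By \eqref{comm} and $L_uf=h-\kappa f$,
\begin{equation}\label{flux}
\begin{aligned}
\frac d{dt}\langle\chi h,f\rangle&=-2\langle\chi L_u(\chi h),f\rangle\\
&=-2\langle\chi^2h,h\rangle+2\kappa\langle\chi^2h,f\rangle+2i\langle\chi^3h,f\rangle+\frac i\pi\langle\chi^2h,u\rangle\langle\chi u,f\rangle.
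\end{aligned}
\end{equation}
We take real parts, integrate over $|t|\le T$ and $1\le y\le Y$, and let $Y\to\infty$. Note that
\[
\Big|\Re\int_1^Y\chi\,dy\Big|\le\frac\pi2,\qquad-\Re\int_1^\infty\chi^2\,dy=\frac1{1+(x-x_0)^2}.
\]
By \eqref{pos}, the left side of \eqref{flux} contributes at most $\pi E$. The second and third terms on the right contribute at most $2T(2\kappa+1)E$. For the last term we use
\[
|\langle\chi u,f\rangle|\le y^{-1}\sqrt{\beta E},\qquad\int_{-T}^T\|\chi h\|\,\|\chi u\|\,dt\le y^{-1}N(h)N(u),
\]
where the second inequality follows from the semigroup property of the Poisson kernel. Altogether,
\[
2N(h)^2\le C_0E+\tfrac1\pi\sqrt{\beta E}\,N(h)N(u).
\]
All quantities here are finite. For $h=u$ we have $E=\beta\le1$, so $N(u)^2\le C_0\beta$. For general $h$, the last term is then at most $N(h)^2+C_0E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Let $u_n$ be smooth solutions with $u_n(0)\to u_0$ in $\X$, and fix $\kappa$ with $\beta_\kappa(u_n(0))\le1$ for all $n$. For $\lambda\ge1$ write
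\[
u_n=\lambda m_n+h_n,\qquad m_n=(L_{u_n}+\lambda)^{-1}u_n,\qquad h_n=L_{u_n}m_n.
\]
Proposition~\ref{prop:LS} applies to $h_n$. Since $\mu^2(\mu+\lambda)^{-2}(\mu+\kappa)^{-1}\le(\mu+\lambda)^{-1}$ for $\mu\ge0$, the spectral theorem gives
\[
N(h_n)^2\le2C_0\,\beta_\lambda(u_n(0)).
\]
This tends to zero as $\lambda\to\infty$, uniformly in $n$.

For fixed $\lambda$, the functions $m_n(t)$ are uniformly bounded in $H^{1/2}_+$, and they converge weakly for each $t$ by Proposition~\ref{prop:stab}(iii). Multiplication by $(x+i)^{-1}$ is compact from $H^{1/2}$ to $L^2$. By dominated convergence, $m_n/(x+i)$ converges in $L^2([-T,T];L^2_+)$. Therefore $u_n/(x+i)$ is Cauchy in this space, and its limit is $u/(x+i)$ by Theorem~\ref{thm:main}.

Continuity with respect to $u_0$ follows by a diagonal argument. Equation \eqref{pointwise} holds for $u_n$, and each term passes to the limit. So does \eqref{LS} when $\beta_\kappa(u_0)<1$. The case $\beta_\kappa(u_0)=1$ follows because $\beta_\kappa(u_0)$ is strictly decreasing in $\kappa$.
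\end{proof}

\section{Sharpness}\label{sec:sharp}

The ``if'' part of Theorem~\ref{thm:sharp}(i) follows from Theorem~\ref{thm:main}. For the converse, fix $s<-\frac12$. We add to a smooth datum a high-frequency wave that is small in $H^s$ but changes the evolution of the low frequencies.

\subsection{Discontinuity on the line}

Let $a\ne0$ be smooth and set
\[
u_N=a+\sqrt N\,e^{iNx}b,\qquad b=\frac{\sqrt3}{x+i},\qquad\Omega=\frac{x+2i}{x+i},\qquad v=\frac a\Omega.
\]
Then $u_N\to a$ in $H^s$, and $|\Omega|^2=1+|b|^2$ on $\R$. We claim that
\begin{equation}\label{jump}
\Phi_tu_N(z)\to\Phi_tv(z)\qquad\text{for all }t\ne0\text{ and all }z\text{ with }\Im z\text{ large}.
\end{equation}
Since $v\neq a$ and $\Phi_t$ is injective, this proves discontinuity at $a$.

The sequence $u_N$ is bounded in $\A$, so $\beta_1(u_N)$ is bounded. Since $\|k_z\|^2=(4\pi\Im z)^{-1}$, estimate \eqref{ptbound} bounds $\Phi_tu_N(z)$ when $\Im z$ is large. Let $\psi_N$ solve \eqref{kernel} for the datum $u_N$. By \eqref{psienergy}, along a subsequence,
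\[
\psi_N\wk\psi\ \text{ in }H^{1/2}_+,\qquad\theta_N:=T_{\bar u_N}\psi_N\wk\theta\ \text{ in }L^2_+,
\]
\[
h_N:=\sqrt N\,e^{-iNx}\mathbf 1_{[N/2,\infty)}(D)\psi_N\wk h\ \text{ in }L^2(\R).
\]
The equation for $\psi_N$ is
\[
(x-\bar z)\psi_N+2t\big(D\psi_N+a\theta_N+\sqrt Ne^{iNx}b\,\theta_N\big)=\frac i{2\pi}.
\]
Its pointwise limit in $\C_+$ is $(x-\bar z)\psi+2t(D\psi+a\theta)=\frac i{2\pi}$. Testing it on $\R$ against $N^{-1/2}e^{iNx}\zeta$, with $\hat\zeta\in C_c^\infty(\R)$, gives $h+b\theta=0$. Also $\theta_N=\Pi(\bar a\psi_N+\bar bh_N)$, so
\begin{equation}\label{theta}
\theta=\Pi(\bar a\psi+\bar bh),\qquad\text{and hence}\qquad\Pi(|\Omega|^2\theta)=\Pi(\bar a\psi).
\end{equation}
Applying the Toeplitz operator with symbol $1/\bar\Omega$ yields $\Omega\theta=\Pi(\bar v\psi)$. Thus $a\theta=vT_{\bar v}\psi$, and $\psi$ is the solution of \eqref{kernel} for the datum $v$.

The Fourier transform of $(\Omega-1)\theta$ is continuous and vanishes at $0$, because both factors lie in $L^2_+$. By \eqref{theta}, therefore,
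\[
\langle\psi_N,u_N\rangle=\langle\psi_N,a\rangle+\langle h_N,b\rangle\longrightarrow\int_\R(\bar a\psi+\bar bh)\,dx=\hat\theta(0+)=\widehat{\Omega\theta}(0+)=\langle\psi,v\rangle.
\]
The limit does not depend on the subsequence, and \eqref{jump} follows from \eqref{EFR}.\qed

\subsection{Discontinuity on the torus}

Let $a$ be a polynomial in $e^{ix}$ with $\hat a(0)\,\widehat{|a|^2}(1)\ne0$. Set
\[
u_N=a+Be^{iNx},\qquad B=N^\gamma,\qquad\tfrac12<\gamma<\min(1,-s),
\]
so that $u_N\to a$ in $H^s$. Put $f_N(t)=e^{2itL_{u_N}}1$ and $\theta_N=T_{\bar u_N}f_N$. We have $q_1^{u_N}(f_N)=1+|\hat a(0)|^2$, so $f_N$ is bounded in $H^{1/2}$ and $\theta_N$ in $L^2$, uniformly in $t$. They satisfy
\begin{equation}\label{fN}
\tfrac1{2i}\partial_tf_N=Df_N+a\theta_N+Be^{iNx}\theta_N.
\end{equation}
We read \eqref{fN} at three ranges of frequencies, in the sense of distributions in $t$.

At frequency $N+k$, with $k\ge0$ fixed, it gives $B\hat\theta_N(\cdot,k)=O(\sqrt N)$. Hence $\hat\theta_N(\cdot,k)\to0$ weak-$*$ in $L^\infty(\R)$. At a fixed frequency $k$, Duhamel's formula then gives $\hat f_N(t,k)\to\delta_{k0}$ for each $t$. At frequency $N-1$ the last term of \eqref{fN} vanishes, so $\hat f_N(\cdot,N-1)=O(1/N)$. By \eqref{EFT},
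\[
e^{it}\,\widehat{\Phi_tu_N}(1)=\langle a,Sf_N(t)\rangle+B\,\overline{\hat f_N(t,N-1)}\longrightarrow\hat a(1)
\]
as distributions in $t$. On the other hand, \eqref{CCM} shows that $e^{it}\widehat{\Phi_ta}(1)$ has derivative $-2i\hat a(0)\widehat{|a|^2}(1)\ne0$ at $t=0$. So $\Phi_tu_N$ does not converge to $\Phi_ta$ in $C([-T,T];\Hol)$. This completes the proof of Theorem~\ref{thm:sharp}(i).\qed

\subsection{Norm inflation}

We prove Theorem~\ref{thm:sharp}(ii). Now let $s<0$, $b=(x+i)^{-1}$ and $u_M(t)=\Phi_t(Mb)$, with $M\to\infty$. We first show that
\begin{equation}\label{supsmall}
\sup_{x\in\R}|u_M(1,x+i)|=o(M).
\end{equation}
Let $x_M\in\R$ be arbitrary, and let $\psi_M$ solve \eqref{kernel} with $t=1$ and $z=x_M+i$:
\[
(w+i-x_M)\psi_M+2D\psi_M+2M^2\,\frac{\psi_M(w)-\psi_M(i)}{w^2+1}=\frac i{2\pi}.
\]
We have $|u_M(1,z)|=2\pi M|\psi_M(i)|$ and $\|\psi_M\|^2=1/(4\pi)$. Along a subsequence, $\psi_M\wk\psi$ in $L^2_+$ and $x_M/(2M^2)\to\mu\in[-\infty,\infty]$. If $\mu$ is infinite, dividing the equation by $x_M$ gives $\psi=0$. Otherwise, dividing by $2M^2$ gives
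\[
\big(1-\mu(w^2+1)\big)\psi(w)=\psi(i).
\]
Then $\psi$ is an even function in $L^2_+$, so again $\psi=0$. This proves \eqref{supsmall}.

Next, fix $R\ge1$ and let $\kappa=M^2/R^2$. The choice $1-\varphi=(x+i)/(x+iR)$ in \eqref{beta} gives $\beta_\kappa(Mb)\le2\pi R$, and the same bound holds for $u_M(1)$. Write $u_M(1)=(1-\varphi_M)u_M(1)+\varphi_Mu_M(1)$, with $\varphi_M$ a minimizer. Using $\|f(\cdot+i)\|\le\sqrt\kappa\,\|f\|_{\A_\kappa}$ for the first term and \eqref{supsmall} for the second, we get
\[
\|u_M(1,\cdot+i)\|\le\sqrt{2\pi R}\,\big(M/R+o(M)\big).
\]
As $R$ is arbitrary, $\|e^{-D}u_M(1)\|=o(M)$. Since $\|u_M(1)\|=\sqrt\pi M$ and $s<0$, splitting into low and high frequencies yields
\[
\|u_M(1)\|_{H^s}\le\delta_MM\ \text{ with }M^{-1}\le\delta_M\to0,\qquad\text{whereas}\quad\|u_M(0)\|_{H^s}=M\|b\|_{H^s}.
\]

Apply the Galilean symmetry $u\mapsto e^{i(x-t)}u(t,x-2t)$, which moves the Fourier support into $[1,\infty)$. Then apply the scaling \eqref{scaling} with $\lambda^{-s}=M\sqrt{\delta_M}$, so that $\lambda\to\infty$. Up to constants, these two operations multiply the $H^s$ norms by $\lambda^s$. The resulting solution has norm $\gtrsim\delta_M^{-1/2}$ at time $0$ and norm $\lesssim\delta_M^{1/2}$ at time $\lambda^{-2}$. The symmetry $u\mapsto\overline{u(\lambda^{-2}-t,-x)}$ exchanges these two times, which completes the proof.\qed

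\end{document}
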